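\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{oldthm}{Theorem}
\renewcommand{\theoldthm}{\Alph{oldthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prob}{Problem}[section]
\newtheorem*{cconj}{Chern Conjecture}
\newtheorem*{spp}{The Second Pinching Problem}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The pinching constant $n/4$ in Chern conjecture]{The pinching constant $n/4$ in Chern conjecture for minimal hypersurfaces and its application}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact minimal hypersurface in $\mathbb S^{n+1}$ with $0\le |A|^2-n\le\frac n4$ is a Clifford torus. The scalar curvature is not assumed constant, and the best previous constant was $\frac n{18}$. The same method gives the constant $\frac14$ for immersed self-shrinkers. We reach the conjectured constant $n$ only when $n=3$ and the principal curvatures are distinct. We also show that the last assertion in the stronger version of the Chern conjecture is false.
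\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact minimal hypersurface immersed in the unit sphere $\mathbb S^{n+1}$, with second fundamental form $A$. All manifolds in this paper are connected and have no boundary. The conjecture of Chern \cite{Chern,CDK} is now usually given in three forms \cite{XX,LXXZ}.

\begin{cconj}
{\rm (A) (Standard version)} For each $n$, the constant values that $|A|^2$ can take form a discrete set.\\
{\rm (B) (Refined version)} If $|A|^2$ is constant, then $M$ is isoparametric.\\
{\rm (C) (Stronger version)} Let $(a_1,\dots,a_5)=(0,n,2n,3n,5n)$. If {\rm (i)} $a_k\le|A|^2\le a_{k+1}$ for some $k$, or {\rm (ii)} $|A|^2\ge a_5$, then $M$ is isoparametric. In case {\rm (ii)}, $|A|^2\equiv a_5$.
\end{cconj}

The first interval was settled by Simons \cite{S}, Lawson \cite{L} and Chern--do Carmo--Kobayashi \cite{CDK}: if $|A|^2\le n$, then $M$ is a great sphere or a Clifford torus $\mathbb S^k(\sqrt{k/n})\times\mathbb S^{n-k}(\sqrt{(n-k)/n})$. The next interval is open.

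\begin{spp}
Show that $n\le|A|^2\le2n$ forces $|A|^2\equiv n$ or $|A|^2\equiv2n$, {\rm (i)} when $|A|^2$ is constant, and {\rm (ii)} in general.
\end{spp}

Work on both parts began with Peng and Terng \cite{PT1,PT2}. For (i), their gap $\frac1{12n}$ was enlarged to $\frac n3$ by Yang--Cheng \cite{YC} and to $\frac{3n}7$ by Suh--Yang \cite{SY}. After recent work of Chen \cite{Chen} and Cheng--Li--Wei--Yin \cite{CLWY}, Li--Xu--Xu--Zhao \cite{LXXZ} obtained $\frac{3n}5$. The optimal gap is known if $\operatorname{tr}A^3$ is also constant \cite{GTYZ,Guan}.

For (ii), Peng--Terng found a gap when $n\le5$, and Wei--Xu \cite{WX} and Zhang \cite{Z} extended this to $n\le8$. Ding--Xin \cite{DX1} covered all dimensions, with the constant $\frac n{23}$ for $n\ge6$, and Xu--Xu \cite{XX} obtained $\frac n{22}$. The best result so far is due to Lei--Xu--Xu \cite{LXX1}.

\begin{oldthm}
If $0\le|A|^2-n\le\frac n{18}$, then $|A|^2\equiv n$ and $M$ is a Clifford torus.
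\end{oldthm}

Our main result is the following.

\begin{thm}\label{main}
Let $M$ be a compact minimal hypersurface in $\mathbb S^{n+1}$, $n\ge2$. If $0\le|A|^2-n\le\frac n4$, then $|A|^2\equiv n$ and $M$ is a Clifford torus.
\end{thm}

The earlier proofs use integral estimates only. We first bound $|\nabla A|$ pointwise by a Bernstein-type argument with a sliding barrier, and integrate afterwards. The barrier is applied to $|\nabla A|^2+\frac32F$, where $F$ is the function of Yang--Cheng \cite{YC} that vanishes where $A$ has at most two eigenvalues. The factor $\frac32$ removes the Peng--Terng invariant from the Laplacian, and Lemma \ref{alg} controls what remains. Combining $\Delta\operatorname{tr}A^4$ with $\Delta(\operatorname{tr}A^3)^2$, and estimating the components $h_{iik}$ by Bessel's inequality, are ideas from the constant case \cite{YC,SY,CLWY,LXXZ}.

Next, an immersion $X:M^n\to\mathbb R^{n+1}$ with unit normal $\xi$ is a self-shrinker if $H=-\langle X,\xi\rangle$. For complete self-shrinkers with polynomial volume growth, Cao--Li \cite{CL} proved that $|A|^2\le1$ holds only on hyperplanes and on $\mathbb S^k(\sqrt k)\times\mathbb R^{n-k}$, $1\le k\le n$. The second pinching constant $0.022$ of Ding--Xin \cite{DX2} was raised to $\frac1{21}$ in \cite{XX}, and then by Lei--Xu--Xu \cite{LXX2}.

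\begin{oldthm}
A complete self-shrinker with polynomial volume growth and $0\le|A|^2-1\le\frac1{18}$ is a round sphere or a cylinder.
\end{oldthm}

In Section \ref{sec3} we prove

\begin{thm}\label{shr}
Let $M$ be a complete immersed self-shrinker in $\mathbb R^{n+1}$ with polynomial volume growth. If $0\le|A|^2-1\le\frac14$, then $|A|^2\equiv1$ and $M$ is a round sphere or a cylinder.
\end{thm}

For properly embedded self-shrinkers, Li--Zhao \cite{LZ} need only $|A|^2<\frac32$. So Theorem \ref{shr} is new only when $M$ is not assumed embedded.

Theorem \ref{main} falls short of the conjectured interval $[n,2n]$. In Section \ref{sec4} we obtain the whole interval in one special case, and we disprove (C)(ii).

\begin{thm}\label{three}
Let $M$ be a compact minimal hypersurface in $\mathbb S^4$ with three distinct principal curvatures at every point. If $|A|^2\le6$, then $|A|^2\equiv6$ and $M$ is Cartan's minimal isoparametric hypersurface.
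\end{thm}

\begin{thm}\label{seven}
For every $\eta>0$ there are $n$ and a compact embedded minimal hypersurface in $\mathbb S^{n+1}$ on which $(7-\eta)n\le|A|^2\le(7+\eta)n$.
\end{thm}

\section{Minimal hypersurfaces in the unit sphere}\label{sec2}

Let $M$ be as in Theorem \ref{main}, and write $S=|A|^2$ and $u=S-n$. If $n=2$, Simons' identity reads $\Delta\log S=-2u$, and integration gives $u\equiv0$. From now on $n\ge3$.

At a given point choose an orthonormal frame in which $A$ has components $h_{ij}=\lambda_i\delta_{ij}$. The components $h_{ijk}$ of $\nabla A$ are totally symmetric. Set $f_m=\sum_i\lambda_i^m$, $\tau=f_3/S$, and
\[
B_1=\sum\lambda_i^2h_{ijk}^2,\qquad B_2=\sum\lambda_i\lambda_jh_{ijk}^2,\qquad C=\sum\lambda_ih_{ijk}^2,
\]
\[
F=\Big|A^2-\tau A-\frac SnI\Big|^2=f_4-\tau^2S-\frac{S^2}n,\qquad
\Phi=F+\frac{u^2}n=f_4-\tau^2S-2S+n,
\]
\[
D=B_1-\sum(\lambda_i+\lambda_j+\lambda_k-\tau)^2h_{ijk}^2+S|\nabla\tau|^2 .
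\]
The functions $F$, $\Phi$ and $D$ do not depend on the choice of unit normal. We have $2S\Phi=\sum_{i,j}(\lambda_i-\lambda_j)^2(1+\lambda_i\lambda_j)^2$ and
\begin{equation}\label{cap}
0\le F\le\min_{c\in\mathbb R}\sum_i\lambda_i^2(\lambda_i-c)^2\le\frac S4(\lambda_{\max}-\lambda_{\min})^2\le\frac{S^2}2 .
\end{equation}
We use the following formulas of Simons and Peng--Terng \cite{S,PT2}; see also \cite[Section 2]{XX}.
\begin{gather}
\Delta h_{ij}=-uh_{ij},\qquad \tfrac12\Delta S=|\nabla A|^2-Su,\label{sim}\\
\tfrac12\Delta|\nabla A|^2=|\nabla^2A|^2+(2n+3-S)|\nabla A|^2-3(B_1-2B_2)-\tfrac32|\nabla S|^2,\label{boch}\\
|\nabla^2A|^2\ge\tfrac32S\Phi+\frac{3Su^2}{2(n+4)},\label{hess}\\
\int_M(B_1-2B_2)=\int_M\big(S\Phi+Su-\tfrac14|\nabla S|^2\big).\label{PT}
\end{gather}

\begin{lemma}\label{lap}
We have
\[
\tfrac12\Delta\big(|\nabla A|^2+\tfrac32\Phi\big)\ge(n-u)\big(|\nabla A|^2+\tfrac32F\big)-\tfrac32D-\tfrac32|\nabla S|^2-\frac{6Su^2}{n(n+4)}
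\]
and $n\int_MF=\int_M\big(\frac12D+\frac14|\nabla S|^2\big)$.
\end{lemma}

\begin{proof}
By \eqref{sim}, $\frac12\Delta f_4=4B_1+2B_2-2uf_4$ and $\Delta f_3=6C-3uf_3$. Also
\[
\tfrac12\Delta(\tau^2S)=\tau\Delta f_3-\tfrac12\tau^2\Delta S+S|\nabla\tau|^2 .
\]
Expanding the square in $D$ gives $D=-2B_1-6B_2+6\tau C-\tau^2|\nabla A|^2+S|\nabla\tau|^2$. Hence
\begin{equation}\label{f4}
\tfrac12\Delta(f_4-\tau^2S)=2(B_1-2B_2)-D-2u(f_4-\tau^2S),
\end{equation}
and so
\begin{equation}\label{Phi}
\tfrac12\Delta\Phi=2(B_1-2B_2)-D-2|\nabla A|^2-2u\Phi-2u^2 .
\end{equation}
Add $\frac32$ times \eqref{Phi} to \eqref{boch} and use \eqref{hess}. The first assertion follows, because
\[
\tfrac32(S-2u)\Phi-3u^2=\tfrac32(n-u)F-\frac{3Su^2}{2n}.
\]
For the second, integrate \eqref{Phi}, and use \eqref{PT} and $\int_M|\nabla A|^2=\int_MSu$.
\end{proof}

The next lemma is purely algebraic.

\begin{lemma}\label{alg}
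With $\sigma=\frac1n$, we have
$\displaystyle D+\frac\sigma2|\nabla S|^2\le\Big(\frac S3+\frac{3F}S\Big)|\nabla A|^2$.
\end{lemma}

\begin{proof}
Both sides are quadratic forms in the $h_{ijk}$, with coefficients homogeneous of degree two in the $\lambda_i$. So we may assume $S=1$ at the point considered. A component with three distinct indices does not occur in $\nabla S$ or $\nabla\tau$, and its symmetrized coefficient in $D$ is at most $\frac13(\lambda_i^2+\lambda_j^2+\lambda_k^2)\le\frac13$. The other components split into blocks $(h_{iik})_{1\le i\le n}$, one for each $k$.

Fix $k$. Put $x_i=h_{iik}$, $m_k=1$, $m_i=3$ for $i\ne k$, and
\[
t=\lambda_k,\qquad z=t^2\in[0,1],\qquad J=1+2z,\qquad \mu=t-\tau,
\]
\[
N=\sum_im_ix_i^2,\qquad a=\sum_i\lambda_ix_i,\qquad p=\sum_i\lambda_i^2x_i-ta,\qquad q=\mu a .
\]
Then $\nabla_kS=2a$ and $\nabla_k\tau=3p+2q+ta$. The block contributes $N$ to $|\nabla A|^2$, and it contributes
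\[
\sum_im_i\big[\tfrac13(2\lambda_i^2+z)-(2\lambda_i+\mu)^2\big]x_i^2+(3p+2q+ta)^2
\]
to $D$. Since $(2\lambda+\mu)^2-\frac23\lambda^2=\frac{10}3(\lambda+\frac35\mu)^2-\frac15\mu^2$, we must show that
\[
\mathcal G:=\tfrac{10}3\sum_im_iy_i^2+\tfrac13\big(1-z-\tfrac35\mu^2\big)N+3FN-(3p+2q+ta)^2-2\sigma a^2
\]
is nonnegative, where $y_i=(\lambda_i+\frac35\mu)x_i$. We estimate the first three terms in turn.

\emph{First term.} Let $W=\sum\lambda_iy_i=p+\frac35q+ta$. Minimality gives $\sum\lambda_i=\sum x_i=0$, so $\sum y_i=a$. For any reals $\omega_i$,
\[
\sum m_iy_i^2\ge2\sum\omega_iy_i-\tfrac13\Big(\sum\omega_i^2+2\omega_k^2\Big).
\]
Taking $\omega_i=3\lambda_iW/J+\frac32\sigma a$, we get
\begin{equation}\label{t1}
\tfrac{10}3\sum m_iy_i^2\ge\frac{10W^2-20\sigma tWa}J+\big(\tfrac{15}2\sigma-5\sigma^2\big)a^2 .
\end{equation}

\emph{Second term.} We have $|\mu|=|\sum_{i\ne k}\lambda_i^2(t-\lambda_i)|\le(1-z)(|t|+\sqrt{1-z})$. Thus $\mu^2\le\big(\frac{1+\sqrt2}2\big)^2(1-z)\le\frac53(1-z)$. The Cauchy--Schwarz inequality gives $a^2\le JN/3$. Hence
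\begin{equation}\label{t2}
\tfrac13\big(1-z-\tfrac35\mu^2\big)N\ge\frac{(1-z)a^2-\frac35q^2}J .
\end{equation}

\emph{Third term.} The vector $b_i=\lambda_i^2-\tau\lambda_i-\sigma$ has squared length $F$ and is orthogonal to the unit vector $(\lambda_i)$. Put $\beta=\sum b_ix_i=p+q$. Bessel's inequality, applied to $(x_i)$ and to the $k$th coordinate vector, gives
\[
F\sum x_i^2\ge\beta^2+Fa^2,\qquad zF+b_k^2\le F .
\]
Moreover $t\beta-b_ka=\sum_{i\ne k}(tb_i-b_k\lambda_i)x_i$ and $\sum_i(tb_i-b_k\lambda_i)^2=zF+b_k^2$. So $(t\beta-b_ka)^2\le F\sum_{i\ne k}x_i^2$. Since $F\ge b_k^2$ and $b_ka=tq-\sigma a$, we obtain
\begin{equation}\label{t3}
FN\ge(p+q)^2+2(tp+\sigma a)^2+(tq-\sigma a)^2 .
\end{equation}

Insert \eqref{t1}--\eqref{t3} into $\mathcal G$. Add the term $\frac14[(q-ta)^2-a^2]=\frac14(\tau^2-1)a^2\le0$, and discard the terms in $\sigma^2$, whose sum is $4\sigma^2a^2$. This shows that $J\mathcal G$ is at least the quadratic form in $(p,q,a)$ whose symmetric matrix $Q$ has the entries
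\begin{align*}
Q_{11}&=4-6z+12z^2, & Q_{13}&=t\big[7-6z+\sigma(12z-4)\big],\\
Q_{12}&=3-6z, & Q_{23}&=t\big[\tfrac{15}4-\tfrac92z-\sigma(9+6z)\big],\\
Q_{22}&=\tfrac94+\tfrac32z+6z^2, & Q_{33}&=\tfrac34+\tfrac{31}4z-\tfrac32z^2+\sigma\big(\tfrac{11}2-9z\big).
\end{align*}
As $Q$ is affine in $\sigma$, it suffices to prove $Q\ge0$ for $\sigma=0$ and $\sigma=\frac13$. By continuity we may take $0<z\le1$. Then $Q_{11}>0$ and
\[
Q_{11}Q_{22}-Q_{12}^2=\tfrac32z(19+4z-12z^2+48z^3)>0 .
\]
For $\sigma=0$,
\begin{align*}
z^{-1}\det Q&=\tfrac{99}8-\tfrac{315}4z+99z^2+558z^3+126z^4-108z^5\\
&\ge12-79z+99z^2+558z^3\ge4+\tfrac12z .
\end{align*}
For $\sigma=\frac13$,
\begin{align*}
z^{-1}\det Q&=\tfrac{197}8-\tfrac{1019}{12}z+\tfrac{226}3z^2+436z^3-162z^4-108z^5\\
&\ge24-85z+75z^2+166z^3\ge3+20z .
\end{align*}
In the last steps we compared the convex cubics with their tangent lines at $z=\frac16$ and $z=\frac13$, respectively. Hence $Q\ge0$.
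\end{proof}

We now normalize. Let $\sigma=\frac1n$, $\varepsilon=\frac6{n(n+4)}$, $L=\frac\sigma2\Delta$, and
\[
v=\sigma u,\quad s=1+v,\quad P=\sigma^2|\nabla A|^2,\quad f=\sigma^2F,\quad g=\sigma^3|\nabla S|^2,\quad d=\sigma^3D .
\]
Put $Y=P+\frac32f$. The hypothesis, \eqref{cap}, \eqref{sim} and Lemmas \ref{lap} and \ref{alg} become
\begin{gather}
0\le v\le\tfrac14,\qquad0\le f\le\tfrac12s^2,\qquad0\le\sigma\le\tfrac13,\qquad0\le\varepsilon\le\min\{\sigma,\tfrac27\},\label{n0}\\
L\chi(v)=\chi'(v)(P-sv)+\tfrac12\chi''(v)g\quad\text{for every smooth }\chi,\label{n1}\\
L\big(Y+\tfrac32\sigma v^2\big)\ge(1-v)Y-\tfrac32d-\tfrac32g-\varepsilon sv^2,\label{n2}\\
\int_Mf=\int_M\big(\tfrac12d+\tfrac14g\big),\label{n3}\\
d\le\Big(\frac s3+\frac{3f}s\Big)P-\frac\sigma2g.\label{n4}
\end{gather}
The rest of the argument uses only these relations.

\begin{lemma}\label{point}
We have $Y\le0.305\,s$ on $M$.
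\end{lemma}

\begin{proof}
Define
\[
\chi_0(v)=0.3+0.46v-\tfrac32v^2,\qquad\chi_1(v)=\tfrac94-\tfrac94v-\tfrac32v^2 .
\]
For $0\le\theta\le1$ put $\chi_\theta=(1-\theta)\chi_0+\theta\chi_1$ and
\[
Y_\theta=\chi_\theta(v)-\tfrac34\sigma v^2,\qquad K_\theta=-\chi_\theta'(v)-\tfrac32\sigma v,\qquad w_\theta=Y-Y_\theta .
\]
Then $w_\theta=(Y+\frac32\sigma v^2)-(\chi_\theta+\frac34\sigma v^2)$. When we apply \eqref{n1}, \eqref{n2} and \eqref{n4}, the terms in $g$ cancel, and
\begin{equation}\label{E}
Lw_\theta\ge E_\theta:=(1-v)\big(P+\tfrac32f\big)-\Big(\frac s2+\frac{9f}{2s}\Big)P+K_\theta(P-sv)-\tfrac27sv^2 .
\end{equation}

We claim that $E_\theta>0$ for all $v\in[0,\frac14]$ and all real numbers $P,f$ with $P+\frac32f=Y_\theta$. Eliminating $f$, we find
\[
12sE_\theta=\big(6(P-sv)-Z_\theta\big)^2+H_\theta-Z_\theta^2,
\]
where
\[
Z_\theta=3Y_\theta+\tfrac12s^2-6sv-sK_\theta,\qquad H_\theta=12s(1-4v)Y_\theta+6s^2v\big(\tfrac{31}7v-1\big).
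\]
Since $H_\theta-Z_\theta^2$ is concave in $\theta$, it suffices to show that it is positive for $\theta=0$ and $\theta=1$. Write $r=\sigma(\frac32v-\frac34v^2)\in[0,\frac v2]$.

\emph{Case I: $\theta=0$.} Here $Z_0=1.86-6.16v-13v^2+r$ and $Y_0\ge0.3$. So
\[
H_0\ge h(v):=3.6-16.8v+\tfrac6{35}v^2+\tfrac{330}7v^3+\tfrac{186}7v^4 .
\]
The function $h$ decreases on $[0,\frac14]$, and $h(\frac14)=\frac{225}{896}>\frac14$. As $Z_0\ge-0.4925$, we are done if $Z_0\le0$. If $Z_0>0$, then
\begin{align*}
H_0-Z_0^2&\ge h(v)-(1.86-5.66v-13v^2)^2\\
&\ge0.14+4.25v+16v^2-101v^3-143v^4\ge0.14-1.2v^2>0 .
\end{align*}

\emph{Case II: $\theta=1$.} Put $\zeta=1-4v$. Then
\[
Z_1=5-17v-13v^2+r=\zeta(5+3v)+r-v^2,\qquad|r-v^2|\le\tfrac v2 .
\]
Hence
\[
Z_1^2\le\zeta(5+3v)(5-16v)+\tfrac14v^2\le25\zeta+\tfrac14v^2 .
\]
On the other hand, $12sY_1\ge27-14v$ and $\frac{31}7v-1=\frac37v-\zeta$, so $H_1\ge\zeta(27-24v)+2v^2$. Keeping the term $-65v$ in $(5+3v)(5-16v)\le25-65v$, we obtain
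\[
H_1-Z_1^2\ge\zeta(2+41v)+\tfrac74v^2>0 .
\]
This proves the claim.

For fixed $v$ and $f\le\frac12s^2$, the function $E_1$ increases with $P$, because
\[
\frac{\partial E_1}{\partial P}\ge1-v-\tfrac{11}4s+\tfrac94+\tfrac52v=\tfrac12-\tfrac54v>0 .
\]
By the claim and \eqref{E}, $Lw_1>0$ wherever $w_1\ge0$. The maximum principle gives $\max w_1<0$. If $\max w_0\ge0$, then $\max w_\theta=0$ for some $\theta\in[0,1)$. At a maximum point of this $w_\theta$ we would have $0\ge Lw_\theta\ge E_\theta>0$, which is impossible. Therefore
\[
Y<\chi_0(v)=0.3s+0.16v-\tfrac32v^2\le0.305\,s .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Integrate \eqref{n2} and use \eqref{n3}. This gives
\begin{equation}\label{int}
0\ge\int_M\Big[(1-v)P+\tfrac12(1-3v)f-d-\tfrac54g-\varepsilon sv^2\Big].
\end{equation}
Integrating \eqref{n1} with $\chi=v$ and $\chi=\frac12v^2$, we get $\int_MP=\int_Msv$ and $\int_Msv^2=\int_M(vP+\frac12g)$. By \eqref{n0},
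\[
\tfrac12\int_Mg\le\int_M\big(\tfrac14-v\big)P,\qquad\int_M\Big(\frac\sigma2g-\varepsilon sv^2\Big)\ge-\tfrac13\int_MvP .
\]
Substituting these two inequalities and \eqref{n4} into \eqref{int}, we obtain
\begin{equation}\label{fin}
0\ge\int_M\Big(\alpha_1P+\alpha_2f-\frac{3fP}s\Big),\qquad\alpha_1=\tfrac1{24}+\tfrac56v,\quad\alpha_2=\tfrac12(1-3v).
\end{equation}
The function $\sqrt{3\alpha_1/2}+\sqrt{\alpha_2}$ is concave on $[0,\frac14]$. Its values at the endpoints are $\frac14+\frac1{\sqrt2}$ and $\frac{\sqrt3+1}{\sqrt8}$, and both exceed $\sqrt{0.916}$. By the Cauchy--Schwarz inequality and Lemma \ref{point},
\[
0.916\,fP\le(\alpha_1P+\alpha_2f)\big(P+\tfrac32f\big)\le0.305\,s\,(\alpha_1P+\alpha_2f).
\]
Thus $3fP/s\le\frac{915}{916}(\alpha_1P+\alpha_2f)$, and \eqref{fin} forces $P\equiv0$. So $\nabla A=0$, and \eqref{sim} gives $S\equiv n$. By \cite{CDK,L}, $M$ is a Clifford torus.
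\end{proof}

\section{Self-shrinkers in the Euclidean space}\label{sec3}

Let $M$ be as in Theorem \ref{shr}. We keep the definitions of $S$, $\tau$, $B_1$, $B_2$ and $D$, and now set
\[
F=|A^2-\tau A|^2=f_4-\tau^2S,\qquad\mathcal L=\Delta-\langle X,\nabla\,\cdot\,\rangle,\qquad\rho=e^{-|X|^2/2}.
\]
Polynomial volume growth implies that $X$ is proper \cite{CZ}. The mean curvature flow $\sqrt{-2t}\,X$, $-1\le t\le-\frac12$, has bounded curvature. Hence all covariant derivatives of $A$ are bounded on $M$, by the interior estimates of Ecker--Huisken \cite{EH}. This justifies the integrations by parts below.

The following formulas are in \cite{DX2} and \cite[Section 3]{XX}:
\begin{gather*}
\mathcal Lh_{ij}=(1-S)h_{ij},\qquad|\nabla^2A|^2\ge\tfrac32SF,\\
\tfrac12\mathcal L|\nabla A|^2=|\nabla^2A|^2+(2-S)|\nabla A|^2-3(B_1-2B_2)-\tfrac32|\nabla S|^2,\\
\int_M(B_1-2B_2)\rho=\int_M\big(SF-\tfrac14|\nabla S|^2\big)\rho .
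\end{gather*}

\begin{proof}[Proof of Theorem \ref{shr}]
Put $\sigma=\varepsilon=0$, $L=\frac12\mathcal L$, and
\[
s=S,\quad v=S-1,\quad P=|\nabla A|^2,\quad f=F,\quad g=|\nabla S|^2,\quad d=D .
\]
The derivation of \eqref{f4} gives $LF=2(B_1-2B_2)-D-2vF$. With \eqref{cap} and the formulas above, this yields \eqref{n0}--\eqref{n3}, where all integrals now carry the weight $\rho$. In the proof of Lemma \ref{alg}, the conditions $\sum\lambda_i=\sum x_i=0$ are used only in terms that contain the factor $\sigma$. So that proof, with $\sigma=0$, gives \eqref{n4}.

It remains to replace the maximum points in Lemma \ref{point}. Each $w_\theta$ is bounded, so $w_\theta-|X|^2/j$ attains its maximum at some point $x_j$. Since $\mathcal L|X|^2=2n-2|X|^2$, we have
\[
w_\theta(x_j)\to\sup w_\theta,\qquad Lw_\theta(x_j)\le n/j .
\]
Along a subsequence, $(v,P,f)(x_j)$ converges, and $E_\theta\le0$ at the limit. The proof of Lemma \ref{point} therefore applies with suprema in place of maxima. The proof of Theorem \ref{main} then gives $\nabla A=0$ and $S\equiv1$, and the conclusion follows from \cite{CL}.
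\end{proof}

\section{The optimal constant and the stronger version}\label{sec4}

The vector field in the next proof corresponds to the $2$-form that de Almeida--Brito \cite{AB} used for constant $S$. The weight $S^{1/3}$ removes that assumption.

\begin{proof}[Proof of Theorem \ref{three}]
Let $e_1,e_2,e_3$ be a local principal frame. The field
\[
V=\sum_k(\dv e_k)e_k=-\sum_k\nabla_{e_k}e_k
\]
is globally defined. For $\{i,j,k\}=\{1,2,3\}$ write $\alpha_k=\lambda_k-\lambda_i$ and $\beta_k=\lambda_k-\lambda_j$. From $\langle\nabla_{e_l}e_k,e_i\rangle=h_{ikl}/(\lambda_k-\lambda_i)$ we get $\dv e_k=h_{iik}/\alpha_k+h_{jjk}/\beta_k$. The Bochner formula gives
\[
\dv\big(\nabla_{e_k}e_k-(\dv e_k)e_k\big)=\operatorname{Ric}(e_k,e_k)-\frac{2(h_{iik}h_{jjk}-h_{123}^2)}{\alpha_k\beta_k}.
\]
Since $\sum_k(\alpha_k\beta_k)^{-1}=0$, summing over $k$ yields
\[
-\dv V=\frac{6-S}2-\sum_k\frac{h_{iik}h_{jjk}}{\alpha_k\beta_k}.
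\]
By minimality, $\nabla_kS=-2(\alpha_kh_{iik}+\beta_kh_{jjk})$ and $3S=2(\alpha_k^2-\alpha_k\beta_k+\beta_k^2)$. Hence
\[
-\dv(S^{1/3}V)=S^{1/3}\Big(\frac{6-S}2+\frac1{3S}\sum_l|\nabla\lambda_l|^2\Big).
\]
If $S\le6$, integration shows that $S\equiv6$ and that the $\lambda_l$ are constant. So $M$ is Cartan's hypersurface \cite{Ca}.
\end{proof}

The examples in Theorem \ref{seven} are unions of leaves of a composed Clifford foliation in the sense of Radeschi \cite{R}. They come from a closed curve in the leaf space, in the manner of Hsiang--Lawson \cite{HL}.

\begin{proof}[Proof of Theorem \ref{seven}]
For each $m$ choose $l\ge m^2$ and symmetric matrices $T_1,\dots,T_{2m}$ on $\mathbb R^{2l}$ with $T_iT_j+T_jT_i=2\delta_{ij}I$; see \cite{FKM}. Let $n=2l-2$. On $\mathbb S^{n+1}$ the functions $\pi_i=\langle T_ix,x\rangle$ satisfy
\[
\Delta\pi_i=-4l\pi_i,\qquad\langle\nabla\pi_i,\nabla\pi_j\rangle=4(\delta_{ij}-\pi_i\pi_j).
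\]
Put $\kappa=\sqrt{2/m}$ and $\Lambda=8(l+1)$. Define $y=(y_1,y_2):\mathbb S^{n+1}\to\mathbb R^2$ by
\[
\sum_{i\le m}\pi_i^2=\frac m{l+1}(1+\kappa y_1),\qquad\sum_{i>m}\pi_i^2=\frac m{l+1}(1+\kappa y_2).
\]
Then $\Delta y_a=-\Lambda y_a$ and $\langle\nabla y_a,\nabla y_b\rangle=\Lambda\gamma^{ab}(y)$, where
\[
\gamma^{ab}=(1+\kappa y_a)\delta_{ab}-\frac m{l+1}(1+\kappa y_a)(1+\kappa y_b).
\]
As $m\to\infty$, $\gamma^{ab}\to\delta_{ab}$ smoothly on the disc $\Omega=\{|y|<2\}$. So for large $m$, the inverse matrix $\gamma$ is a metric on $\Omega$, and $y$ is a proper submersion over $\Omega$. The mean of $y_a^2$ over the sphere equals that of $\gamma^{aa}$, which is at most $1$. Hence the image of $y$ meets $\Omega$, and therefore contains it.

Let $c\subset\Omega$ be a radial graph $|y|=1+\phi(\vartheta)$, and let $\varrho$ be the signed $\gamma$-distance from $c$. Then $M=y^{-1}(c)$ is a compact embedded hypersurface, and $\hat\varrho=\Lambda^{-1/2}\varrho\circ y$ is the signed distance from $M$. Moreover,
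\[
\Delta\hat\varrho=\Lambda^{1/2}(\mathcal L_m\varrho)\circ y,\qquad\mathcal L_m=\sum_{a,b}\gamma^{ab}\partial_a\partial_b-\sum_ay_a\partial_a .
\]
Thus $M$ is minimal exactly when $\mathcal L_m\varrho=0$ along $c$. This is a second order differential equation for $\phi$.

In the limit $m\to\infty$ the equation says that the curvature of $c$ equals its support function, and $\phi=0$ is a solution. The linearization there is $-(\phi''+2\phi)$, which is invertible on $2\pi$-periodic functions. By the implicit function theorem there are solutions $\phi_m$ for large $m$. They tend to $0$ in $C^2$, and hence in $C^\infty$ by the equation.

On the corresponding hypersurfaces, the Riccati equation gives
\[
|A|^2+n=-\partial_{\hat\varrho}\Delta\hat\varrho=-\Lambda\,\partial_\varrho(\mathcal L_m\varrho).
\]
In the limit, $\varrho=|y|-1$ and $\mathcal L_\infty\varrho=|y|^{-1}-|y|$. So $-\partial_\varrho(\mathcal L_m\varrho)\to2$ uniformly along the curves. Since $\Lambda/n\to4$, we conclude that $|A|^2/n\to7$ uniformly. Any component of $M$, for $m$ large, is as required.
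\end{proof}

These examples say nothing about (A), (B) or (C)(i). The proof of Lemma \ref{point} relies on the sign of $1-4v$, where the number $4$ comes from the coefficient $3$ in Lemma \ref{alg}. The following questions remain open.

\begin{prob}
Does Theorem \ref{main} hold with $\frac n4$ replaced by $\delta n$ for every $\delta<1$? Does Theorem \ref{shr} hold with $\frac14$ replaced by every $\delta<1$?
\end{prob}

\begin{prob}
In Theorem \ref{three}, replace the assumption of distinct principal curvatures by $|A|^2\ge3$. Must $|A|^2$ be identically $3$ or $6$?
\end{prob}

\end{document}
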